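\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\h{\mathfrak h}
\def\tt{\mathfrak t}
\def\B{\mathfrak B}
\def\K{\mathcal K}
\def\co{\colon\thinspace}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\res}{res}

\begin{document}
\title[Transverse geometry from the foliation algebra]{Recovering transverse geometry from the foliation algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

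\keywords{Riemannian foliation, foliation $C^*$-algebra, Morita equivalence, torus action, marked fan, canonical foliation}
\subjclass[2020]{Primary 53C12, 46L87, Secondary 14M25, 46L80, 57S15, 32M05}

\begin{abstract}
We prove that two Riemannian foliations on compact simply connected manifolds have Morita equivalent $C^*$-algebras if and only if their holonomy pseudogroups are topologically equivalent. For a simply connected complex manifold of algebraic dimension zero with a maximal torus action, we deduce that the $C^*$-algebra of the canonical foliation determines the marked fan up to signs.
\end{abstract}

\maketitle

\section{Introduction}
A complete simplicial fan with irrational rays does not define an algebraic variety, but it does define a foliation. Ishida \cite{Ishida-transverse} made this precise. A compact complex manifold with a maximal torus action carries a canonical holomorphic foliation, and a marked fan classifies such manifolds up to an equivalence generated by equivariant holomorphic torus bundles. The leaf space plays the role of the toric variety. It is usually not Hausdorff, and it has been proposed as a noncommutative toric variety, in the same way as the leaf space of a Kronecker foliation is a noncommutative torus; see \cite{KLMV}, and \cite{Prato, BZ} for related points of view.

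This paper compares two objects attached to a foliated manifold $(M,F)$.
\begin{enumerate}
\item The holonomy pseudogroup up to topological equivalence. This is the transverse structure of $F$.
\item The $C^*$-algebra $C^*(M,F)$ of Connes \cite{Connes-survey} up to Morita equivalence. This is the leaf space of $F$ as a noncommutative space.
\end{enumerate}
The first determines the second. We ask whether the second determines the first. The question is not special to toric geometry, and we study it for Riemannian foliations, among which are all canonical foliations.

\begin{exam}[Foliations by points]\label{exam:points}
If the leaves are points, as for the canonical foliation of a complete nonsingular toric variety, then $C^*(M,F)=C(M)$. It determines the homeomorphism type of $M$ and nothing more. So only a topological conclusion can be expected in general.
\end{exam}

\begin{exam}[Linear foliations of tori]\label{exam:tori}
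Let $1,a,b$ be linearly independent over $\Q$. Consider the universal $C^*$-algebra generated by unitaries $u,v,w$ with
\[
uv=vu,\qquad wu=e^{2\pi ia}uw,\qquad wv=e^{2\pi ib}vw .
\]
It is a crossed product $C(T^2)\rtimes\Z$, and it is also a crossed product $C(S^1)\rtimes\Z^2$. Hence $T^3$ has linear foliations of codimension $2$ and of codimension $1$ with Morita equivalent algebras. Even the codimension is lost.
\end{exam}

\begin{exam}[Linear flows on the $3$-sphere]
Let $a/b$ be irrational, and foliate $S^3$ by the orbits of $(z_1,z_2)\mapsto(e^{iat}z_1,e^{ibt}z_2)$. The algebra is a field of algebras over an interval. An interior fibre is stably an irrational rotation algebra, and it determines only the $\mathrm{GL}_2(\Z)$-orbit of $a/b$ \cite{Rieffel-rotation}. Each end of the interval, however, singles out a line in the $K_0$-group of this fibre. Comparing the values of the trace on the two lines, one finds $|a/b|$ up to inversion.
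\end{exam}

We prove two main results. The first (Theorem \ref{theo:main}) is that the phenomenon of Example \ref{exam:tori} never occurs on simply connected manifolds: \emph{two Riemannian foliations on compact simply connected manifolds have Morita equivalent $C^*$-algebras if and only if their holonomy pseudogroups are topologically equivalent.} There is no assumption on the dimensions, and no genericity or Diophantine condition. In particular, a faithful, locally free, isometric action of $\R^r$ on a compact simply connected manifold is determined by its crossed product, up to conjugacy and a linear change of parameters (Corollary \ref{coro:actions}).

The second result (Theorem \ref{theo:fan}) returns to toric geometry. For simply connected manifolds with maximal torus actions whose canonical foliation is totally irrational, for instance those of algebraic dimension zero, the Morita class of the algebra is the same datum as the marked fan up to the signs of its marked vectors. Under a combinatorial condition the signs are determined too. Then the algebra remembers the transverse complex structure (Corollary \ref{coro:signs}).

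Let us place these results among earlier ones. The foliation algebra together with a Cartan subalgebra determines the holonomy groupoid of a transversal \cite{Renault}; here no subalgebra is given. Foliations of the plane were studied through their algebras by Wang \cite{Wang}. The simple fibres of our algebras are stably noncommutative tori, which have many Morita equivalences that do not come from maps of foliations \cite{Elliott, RS}. The topological classification of linear holomorphic flows goes back to Camacho, Kuiper and Palis \cite{CKP}. The basic cohomology of the canonical foliation was computed from the marked fan in \cite{Ishida-transverse, IKP}, and Theorem \ref{theo:fan} goes in the opposite direction, from an algebra to the fan. It may be compared with Masuda's recovery of characteristic vectors from equivariant cohomology \cite{Masuda}. We rely on the description of Riemannian foliations by Haefliger and Salem \cite{HS1} and on the Thom isomorphism and trace formula of Connes \cite{Connes-geom, Connes-Thom}.

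The obstacle in the proof is that a Morita equivalence acts on the $K$-theory of a generic fibre, an exterior algebra, as an additive isomorphism which need not respect degrees or products. We do not try to correct it. The degenerations of the fibres and the $2$-spheres in the base single out the images of certain contraction operators. These subgroups and the trace determine the absolute values of a family of determinants. Simple connectivity guarantees that there are enough of them to rebuild the foliation.

The plan is as follows. Section \ref{sec:pre1} recalls how Riemannian foliations are described by torus actions on orbifolds. In Section \ref{sec:top} we list data on the orbit space which determine such an action topologically. Section \ref{sec:pre2} collects the facts we need on crossed products. In Section \ref{sec:K} we read off the data from $K$-theory. The first main result is proved in Section \ref{sec:fund} and the second in Section \ref{sec:fan}.

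\section{Preliminaries 1}\label{sec:pre1}

\subsection{Riemannian foliations and torus actions on orbifolds}
All orbifolds are effective. We write $|Y|$ for the underlying space of an orbifold $Y$. Fundamental groups, homology and cohomology of orbifolds are those of their classifying spaces. An \emph{isomorphism of topological orbifolds} is a homeomorphism of underlying spaces which lifts locally to homeomorphisms of charts. Two pseudogroups are \emph{topologically equivalent} if they are equivalent in the sense of \cite{Haefliger} as pseudogroups of homeomorphisms.

\begin{defn}\label{defn:triple}
A \emph{Killing triple} $(Y,T,H)$ consists of the following.
\begin{enumerate}
\item A compact, connected, simply connected smooth orbifold $Y$.
\item A compact torus $T$ acting smoothly and effectively on $Y$.
\item A dense subgroup $H\subset T$, the injective image under $\exp$ of a subspace $\h\subset\tt$, which acts locally freely.
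\end{enumerate}
Two Killing triples are \emph{equivalent} if there are an isomorphism $\alpha\co T\to T'$ with $\alpha(H)=H'$ and an $\alpha$-equivariant isomorphism of topological orbifolds $Y\to Y'$.
\end{defn}

The $H$-orbits foliate $Y$. Equivalent triples have topologically equivalent holonomy pseudogroups, since the lifts to charts map leaves to leaves.

\begin{theo}[{Haefliger--Salem \cite[Theorem 3.4]{HS1}; see also \cite{CT}}]\label{theo:HS}
The holonomy pseudogroup of a Riemannian foliation on a compact simply connected manifold is equivalent to that of a Killing triple.
\end{theo}

For a Killing triple we put
\[
\Gamma=\ker\exp\subset\tt,\quad V=\tt/\h,\quad N=\dim T,\quad r=\dim\h,\quad n=N-r .
\]
The quotient map $q\co\tt\to V$ is injective on $\Gamma_\Q=\Gamma\otimes\Q$. We identify the characters of $T$ with $\Gamma^*=\Hom(\Gamma,\Z)$. The objects attached to a second triple will carry a prime.

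\subsection{Structures around orbits}\label{subsec:slice}
The orbifold $Y$ is orientable. Let $X$ be its oriented orthonormal frame bundle for a $T$-invariant metric, and let $S=\SO(\dim Y)$. Then $X$ is a compact connected orientable manifold on which the connected group $G=S\times T$ acts. The subgroup $S$ acts locally freely with quotient $Y$, and the principal stabilizer of $G$ is trivial. Put
\[
B=X/G=|Y|/T,\qquad D=\dim B .
\]

For $b\in B$, let $G_b$ be the stabilizer of a point over $b$ and $W$ the slice representation. The projection to $T$ gives an exact sequence
\[
1\to K_b\to G_b\to T_b\to1 .
\]
Here $T_b$ is the stabilizer of the points of $|Y|$ over $b$, and the finite group $K_b$ is the local group of $Y$ at these points. The point $b$ has arbitrarily small \emph{slice neighborhoods} $U\cong W/G_b$, over which $|Y|$ is $T\times_{G_b}W$. The representation $W$ is faithful. It preserves the orientation, because $G$ is connected and $G_b$ acts trivially on its own Lie algebra, which embeds in $\tt$. Hence $W^{G_b}$ never has codimension $1$, and $G_b\subset\SO(2)$ if it has codimension $2$. We define
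\begin{align*}
B^0&=\{b\mid G_b=1\},\\
B^1&=\{b\mid G_b\text{ is finite and }\operatorname{codim}W^{G_b}\le2\},\\
B^\partial&=\{b\mid G_b\cong\SO(2)\text{ and }\operatorname{codim}W^{G_b}=2\}.
\end{align*}
The sets $B^0$, $B^1$ and $B^1\cup B^\partial$ are open, dense and connected. In the charts of $Y$, the preimage of $B^\partial$ is a submanifold of codimension $2$, and the preimage of the complement of $B^1\cup B^\partial$ is a locally finite union of submanifolds of codimension at least $3$.

For $b\in B^\partial$, the loop $G_b\to T$ gives a vector
\[
\lambda_b\in\Gamma,
\]
defined up to sign. It is $|K_b|$ times a primitive vector tangent to $T_b$.

Let $Y^1$ be the part of $Y$ over $B^1$. It is a principal $T$-bundle over an orbifold $\B$ with $|\B|=B^1$, whose local groups are the rotation groups $G_b$. Let $c\in H^2(\B;\Gamma)$ be its Chern class and
\[
e\in H^2(B^1;\Gamma_\Q)=H^2(\B;\Gamma_\Q)
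\]
the rational image of $c$.

\begin{lemm}\label{lemm:generate}
The orbifold $\B$ is simply connected. The group $\Gamma$ is generated by $c(H_2(\B;\Z))$ and the vectors $\lambda_b$, $b\in B^\partial$.
\end{lemm}
\begin{proof}
Since $Y$ is simply connected, general position shows that $\pi_1(Y^1)$ is normally generated by the meridians of the preimage of $B^\partial$. Such a meridian is an orbit of the loop $\lambda_b$. The image of $\Gamma=\pi_1(T)$ in $\pi_1(Y^1)$ is central. So $\pi_1(Y^1)$ is generated by the images of the $\lambda_b$. Both claims follow from the exact sequence
\[
\pi_2(\B)\to\Gamma\to\pi_1(Y^1)\to\pi_1(\B)\to1,
\]
in which the first map is, up to sign, evaluation of $c$.
\end{proof}

\begin{lemm}\label{lemm:recognize}
Put $\Sigma=B\setminus B^0$ and let $b\in\Sigma$.
\begin{enumerate}
\item Suppose that $G_b$ is finite. Then $b\in B^1$ if and only if $(B,\Sigma)$ is homeomorphic near $b$ to $(\R^D,\R^{D-2})$.
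\item Suppose that $\dim G_b=1$. Then $b\in B^\partial$ if and only if $(B,\Sigma)$ is homeomorphic near $b$ to $(\R^{D-1}\times[0,\infty),\R^{D-1})$.
\end{enumerate}
\end{lemm}
\begin{proof}
The ``only if'' parts are clear. For the converses, choose neighborhoods $U_1\subset U_2\subset U_3$ of $b$ such that $U_1,U_3$ are concentric slice neighborhoods and $U_2$ has the stated form. The isomorphism $\pi_1(U_1\setminus\Sigma)\to\pi_1(U_3\setminus\Sigma)$ factors through $\pi_1(U_2\setminus\Sigma)$. The free part of $W$ is connected, so $\pi_1(U_3\setminus\Sigma)$ maps onto $\pi_0(G_b)$. Hence $\pi_1(U_2\setminus\Sigma)$ maps onto $\pi_0(G_b)$.

In (1), the group $G_b$ is therefore generated by the image of a meridian of $\Sigma\cap U_2$. The meridian can be moved arbitrarily close to any $x\in\Sigma\cap U_2$. So the generator lies in a conjugate of $G_x$, and $G_x=G_b$. Thus $\Sigma$ coincides with $W^{G_b}$ near $b$, and $W^{G_b}$ has dimension $D-2=\dim W-2$.

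In (2), the group $G_b$ is connected, hence a circle. The strata of $\Sigma$ with finite stabilizer have dimension at most $D-2$. Since $\Sigma$ has dimension $D-1$ near $b$, we get $\dim W^{G_b}=D-1=\dim W-2$.
\end{proof}

\section{Topological equivalence}\label{sec:top}
The aim of this section is the following criterion. Smooth torus actions on orbifolds with a given local structure are classified by a degree $2$ class in \cite{HS2}. We need a statement in which the orbit spaces are only homeomorphic and no local structure is prescribed at the deeper strata.

\begin{prop}\label{prop:reconstruct}
Let two Killing triples be given. Suppose that a homeomorphism $\varphi\co B\to B'$ and a linear isomorphism $g\co V\to V'$ satisfy the following.
\begin{enumerate}
\item $\varphi(B^1)=B'^1$, $\varphi(B^\partial)=B'^\partial$, and $|G_b|=|G'_{\varphi(b)}|$ for $b\in B^1$.
\item $gq(\lambda_b)=\pm q'(\lambda'_{\varphi(b)})$ for $b\in B^\partial$.
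\item $gq(e(z))=q'(e'(\varphi_*z))$ for $z\in H_2(B^1;\Z)$.
\end{enumerate}
Then the triples are equivalent.
\end{prop}

We need two lemmas. The first is a case of Fox's uniqueness of completions of coverings \cite{Fox}.

\begin{lemm}\label{lemm:lift}
Let $O,O'$ be orientable orbifolds and $f\co|O|\to|O'|$ a homeomorphism. Let $O_0\subset O$ be open and $O_0'=f(O_0)$. Suppose that the complements of $O_0$ and $O'_0$ are, in charts, locally finite unions of submanifolds of codimension at least $3$. Suppose also that the local groups at points of $O_0$ and $O_0'$ act by rotations of a plane, and that $f$ preserves their orders. Then $f$ is an isomorphism of topological orbifolds.
\end{lemm}
\begin{proof}
We begin with two observations. First, suppose that $f$ has a continuous lift to charts, defined off a locally finite union of submanifolds of codimension at least $2$. Then the lift extends continuously. Indeed, that union does not separate locally, and the projection of the target chart is the quotient by a finite group. Second, if $f$ and $f^{-1}$ both have continuous local lifts, then these are local homeomorphisms. Indeed, a composite of the two lifts is a lift of the identity. It agrees with an element of the local group on the connected regular part of a small chart, hence everywhere on it.

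Let $y\in O_0$ have local group of order $k>1$. The regular parts of standard neighborhoods of $y$ and of $f(y)$ have fundamental group $\Z$. Using nested neighborhoods, we see that $f$ induces an isomorphism between these groups. So $f$ lifts to the $k$-fold cyclic coverings, which are the regular parts of the charts. By the two observations, $f\co O_0\to O_0'$ is an isomorphism of topological orbifolds.

Now let $y$ be arbitrary. Choose a chart at $y$ which is a ball, so small that $f$ maps its image into the image of a chart at $f(y)$. The part of the ball over $O_0$ is simply connected. By the covering theory of orbifolds, $f$ lifts on this part. We apply the two observations again.
\end{proof}

For $\chi\in\Gamma^*$ and an open set $U\subset B$, a \emph{$\chi$-function over $U$} is a continuous map $u$ from the part of $|Y|$ over $U$ to $S^1$ with $u(ty)=\chi(t)u(y)$. If $\chi$ is trivial on $T_b$, there is a $\chi$-function over every slice neighborhood of $b$.

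\begin{lemm}\label{lemm:log}
Let $U$ be a slice neighborhood of $b$.
\begin{enumerate}
\item $U\cap B^1$ is connected, and every continuous map $U\cap B^1\to S^1$ has a continuous logarithm.
\item A character $\chi$ is trivial on $T_b$ if and only if there is a $\chi$-function over $U\cap B^1$ and $\chi(\lambda_x)=0$ for all $x\in U\cap B^\partial$.
\end{enumerate}
\end{lemm}
\begin{proof}
The ``only if'' part of (2) holds because $T_x\subset T_b$ for $x\in U$. Conversely, suppose that $\chi(\lambda_x)=0$ for all $x\in U\cap B^\partial$, and let $u$ be a $\chi$-function over $U\cap B^1$. Let $W^1\subset W$ be the preimage of $B^1$. It is the complement of finitely many subspaces of codimension at least $2$, so it is connected. Its first homology is generated by the meridians of the subspaces of codimension $2$, and these are orbits of circles $G_x$ with $x\in U\cap B^\partial$.

The restriction of $u$ to $W^1$ has winding number $\pm\chi(\lambda_x)=0$ along these meridians. Hence it equals $e^{2\pi i\ell}$ for a continuous $\ell\co W^1\to\R$. For $\gamma\in G_b$, the function $\ell(\gamma w)-\ell(w)$ has constant exponential, so it is a constant $a(\gamma)$. The map $a\co G_b\to\R$ is a continuous homomorphism, hence zero. Thus $\chi$ is trivial on $T_b$, and $\ell$ descends to $U\cap B^1$. This proves (2), and the case $\chi=0$ gives (1).
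\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reconstruct}]
\emph{Step 1: an isomorphism over $B^1$.} By (1) and Lemma \ref{lemm:lift}, the map $\varphi$ is an isomorphism of topological orbifolds $\B\to\B'$. By (2), (3) and Lemma \ref{lemm:generate}, we have $gq(\Gamma)=q'(\Gamma')$. As $q,q'$ are injective on $\Gamma,\Gamma'$, there is an isomorphism $\alpha\co\Gamma\to\Gamma'$ with $q'\alpha=gq$. It defines an isomorphism $T\to T'$ taking $H$ to $H'$. From now on we identify $T'$ with $T$ and $B'$ with $B$. Then $\lambda_b=\pm\lambda'_b$.

Since $\B$ is simply connected, $H^2(\B;\Gamma)=\Hom(H_2(\B;\Z),\Gamma)$ has no torsion. So $e=e'$ implies $c=c'$. Continuous principal $T$-bundles over $\B$ are classified by their Chern classes. This follows from the exponential sequence, because the sheaf of continuous $\tt$-valued functions on an orbifold is acyclic, by averaging and partitions of unity. We obtain a $T$-equivariant isomorphism of topological orbifolds $f_0\co Y^1\to Y'^1$ over $B^1$.

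By Lemma \ref{lemm:log} (2), applied to both triples with small slice neighborhoods, $T_b=T'_b$ for all $b\in B$. Let $L_b\subset\Gamma^*$ be the group of characters trivial on $T_b$.

\emph{Step 2: correcting $f_0$.} The map $f_0$ need not extend over $B$, so we modify it. For $b\in B$ and $\chi\in L_b$, choose $\chi$-functions $u,u'$ for $Y,Y'$ over a neighborhood of $b$. By Lemma \ref{lemm:log} (1), on the intersection of $B^1$ with a slice neighborhood of $b$ we can write
\[
(u'\circ f_0)/u=e^{2\pi i\ell_\chi}
\]
with $\ell_\chi$ continuous. Near $b$, the function $\ell_\chi$ is well defined and additive in $\chi$ modulo functions that extend continuously to a neighborhood of $b$.

Let $O\subset B$ be open. Call a continuous map $\theta\co O\cap B^1\to\tt$ \emph{good on $O$} if, for every $b\in O$ and $\chi\in L_b$, the function $\ell_\chi+\chi(\theta)$ extends continuously to a neighborhood of $b$. It suffices to check this for $\chi$ in a subgroup of finite index in $L_b$. The condition is local and affine. So good maps can be glued by a partition of unity.

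We show by induction on $j$ that there is a good map on the open set $O_j=\{b\mid\dim T_b\le j\}$, where $O_{-1}=\emptyset$. It is enough to find one on a slice neighborhood $U$ of a point $b$ with $\dim T_b=j$. Let $\theta_0\co B^1\to\tt$ be good on $O_{j-1}$; for $j=0$ take $\theta_0=0$. Choose a basis $\chi_1,\dots,\chi_s$ of $L_b$ and vectors $\xi_1,\dots,\xi_s\in\tt$ with $\chi_a(\xi_{a'})=\delta_{aa'}$. We may take $U$ so small that all $\ell_{\chi_a}$ are defined on $U\cap B^1$. Put
\[
\theta=\theta_0-\sum_{a=1}^s\bigl(\ell_{\chi_a}+\chi_a(\theta_0)\bigr)\xi_a .
\]
Let $x\in U$, so that $L_b\subset L_x$. If $\dim T_x<j$, then the coefficients in the sum extend continuously near $x$. So $\theta$ satisfies the condition at $x$ because $\theta_0$ does. If $\dim T_x=j$, then $L_b$ has finite index in $L_x$, and the condition at $x$ holds because $\ell_{\chi_a}+\chi_a(\theta)=0$. This completes the induction.

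\emph{Step 3: extension.} Let $\theta$ be good on $B$, and put $f=\exp(\theta)\cdot f_0$ over $B^1$. For $b\in B$ and $\chi\in L_b$, the quotient $(u'\circ f)/u$ now extends to a continuous function $\rho$ near $b$. The fibres of $|Y|$ and $|Y'|$ over $b$ are both principal homogeneous spaces of $T/T_b$, whose character group is $L_b$. Hence there is a unique equivariant bijection $f$ between them such that
\begin{equation}\label{eq:extend}
u'\circ f=\rho u\qquad\text{for all }\chi\in L_b .
\end{equation}
This defines an equivariant bijection $f\co|Y|\to|Y'|$. Since $B^1$ is dense, \eqref{eq:extend} holds over a whole neighborhood of $b$. So if $y_k\to y$, every accumulation point of $f(y_k)$ lies over the same point $b$ as $y$ and satisfies the equations defining $f(y)$. By compactness, $f$ is a homeomorphism.

Over $B^1$, the map $f$ preserves the orders of the local groups, because $f_0$ does. Over $b\in B^\partial$ it does too, because $|K_b|$ is the divisibility of $\lambda_b$. Lemma \ref{lemm:lift}, with $O_0$ the part of $Y$ over $B^1\cup B^\partial$, shows that $f$ is an isomorphism of topological orbifolds. This proves the proposition.
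\end{proof}

\section{Preliminaries 2}\label{sec:pre2}

\subsection{The foliation algebra}
Topologically equivalent holonomy pseudogroups give equivalent holonomy groupoids, and hence Morita equivalent foliation algebras \cite{HiS, MRW}.

For a Killing triple, put $L=S\times H$, with $H\cong\R^r$ in its Lie group topology. The $L$-orbits foliate $X$, with the same holonomy pseudogroup as the $H$-orbits on $Y$ up to equivalence. An element of a stabilizer in $L$ with trivial holonomy fixes an open subset of a transversal. It therefore fixes a point of a principal $G$-orbit and is the identity. So the holonomy groupoid is $X\rtimes L$, and the foliation algebra is
\[
A=C(X)\rtimes L .
\]
Since $L$ is amenable, full and reduced crossed products agree.

The algebra $C(B)$ acts on $A$ by central multipliers. It makes $A$ a continuous field over $B$ with fibres $A_b=C(G/G_b)\rtimes L$; see \cite{Rieffel-fields}. For a continuous map $f\co Z\to B$ from a compact metric space, the pull-back of this field is
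\[
f^*A=C(f^*X)\rtimes L,\qquad f^*X=Z\times_BX .
\]
If $b\in B^0$, then $A_b$ is Morita equivalent to $C(T)\rtimes H$. Restricting to a subtorus transverse to $H$, we see that it is Morita equivalent to $C(T^n)\rtimes\Z^r$ for a free minimal action by rotations. The last algebra is simple and has a unique tracial state.

\subsection{$K$-theory and the trace}
We write $K_*=K_0\oplus K_1$. The Thom isomorphism of Connes \cite{Connes-Thom} for $H$ and the Green--Julg theorem \cite{Julg} for $S$ give natural isomorphisms
\begin{equation}\label{eq:Thom}
K_*(f^*A)\cong K_S^*(f^*X),
\end{equation}
which shift the parity by $r$ and commute with boundary maps up to sign. In particular, for $b\in B^0$ the Chern character identifies
\[
K_*(A_b)\cong K^*(T)\cong\Lambda:=\bigwedge\Gamma^* .
\]
This does not depend on the identification of the orbit with $G$, since $G$ is connected. For $v\in\Gamma_\Q$ we denote by $\iota_v$ the contraction with $v$ on $\Lambda_\Q$.

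The trace of $A_b$ defines a homomorphism $\tau\co\Lambda\to\R$, which we take to be zero on $K_1(A_b)$. By uniqueness of the trace, a Morita equivalence between two such algebras preserves $\tau$ up to a nonzero factor \cite{Rieffel-rotation}. Connes' formula for the dual trace \cite{Connes-geom, Connes-Thom} says that $\tau$ is the pairing of the Chern character with the Ruelle--Sullivan current of $H$. In our case it reads, up to a nonzero factor,
\begin{equation}\label{eq:trace}
\tau(x)=x_r(\eta_1,\dots,\eta_r).
\end{equation}
Here $x_r$ is the component of degree $r$ of $x\in\Lambda$, and $\eta_1,\dots,\eta_r$ is a basis of $\h$.

\section{The $K$-theory of the leaf space}\label{sec:K}

\subsection{Local computations}
\begin{lemm}\label{lemm:center}
The center of the multiplier algebra of $A$ is $C(B)$.
\end{lemm}
\begin{proof}
By the Dauns--Hofmann theorem, a central multiplier is a bounded continuous function $h$ on the primitive ideal space of $A$. Over $x\in B^0$ there is exactly one primitive ideal, the kernel $I_x$ of $A\to A_x$. Let $P$ be a primitive ideal over any $b\in B$, and let $x_k\in B^0$ tend to $b$. If $a\notin P$, then $a(b)\ne0$, so $a(x_k)\neq0$ for large $k$ by continuity of the field. This means that $I_{x_k}\to P$. Hence $h(P)=\lim h(I_{x_k})$ depends only on $b$. Since this holds for every such sequence and $B^0$ is dense, the resulting function on $B$ is continuous.
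\end{proof}

Let $\K$ be the sheaf on $B$ associated with the presheaf $U\mapsto K_*(A|_{\overline U})$. Over $B^0$ it is the constant sheaf $\Lambda$. The part of $X$ over a closed slice neighborhood retracts equivariantly to the central orbit. So by \eqref{eq:Thom},
\[
\K_b=K^*_S(G/G_b)=K^*_{G_b}(T),
\]
where $G_b$ acts on $T$ by translations through $T_b$. The specialization map from $\K_b$ to the stalks at nearby points of $B^0$ is the forgetful map
\[
\sigma_b\co K^*_{G_b}(T)\to K^*(T)=\Lambda .
\]
Let $\Lambda_b$ be its image. As above, $L_b\subset\Gamma^*$ is the group of characters trivial on $T_b$.

\begin{lemm}\label{lemm:local}
The following hold.
\begin{enumerate}
\item $\rk\Lambda_b=2^{N-\dim G_b}$.
\item If $G_b$ is abelian, then $\Lambda_b=\bigwedge L_b$ and $\rk\K_b=|K_b|\rk\Lambda_b$.
\item $\K$ is locally constant near $b$ if and only if $b\in B^0$.
\item If $b\in B^1$ and $N\geq1$, then $[\Lambda:\Lambda_b]=|T_b|^{2^{N-1}}$.
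\item If $b\in B^\partial$, then $\iota_{\lambda_b}\Lambda=|K_b|\,\Lambda_b$.
\end{enumerate}
\end{lemm}
\begin{proof}
The group $\Lambda_b$ contains the pull-back $\bigwedge L_b$ of $K^*(T/T_b)$. On the other hand, the equivariant Chern character takes values in $H^*_{G_b}(T;\Q)=H^*(T/T_b;\Q)$. So $\Lambda_b\otimes\Q=\bigwedge L_b\otimes\Q$, which gives (1).

Suppose that $G_b$ is abelian. A $G_b$-bundle on $T$ splits according to the characters of $K_b$, and each of these extends to $G_b$. So $\K_b$ is a sum of $|K_b|$ copies of $K^*(T/T_b)$, each with image $\bigwedge L_b$. This is (2).

For (3), we show that $\sigma_b$ is not bijective if $G_b\ne1$. If $K_b\ne1$, take a representation of $G_b$ that is nontrivial on $K_b$, and subtract the trivial representation of the same dimension. The resulting class is killed by $\sigma_b$, but its restriction to $K_{K_b}(\mathrm{pt})$ is nonzero. If $K_b=1$, then $G_b=T_b$, and $\Lambda_b\ne\Lambda$ by (2).

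In (4), the group $L_b$ has index $|T_b|$ in $\Gamma^*$, so $\bigwedge^jL_b$ has index $|T_b|^{\binom{N-1}{j-1}}$ in $\bigwedge^j\Gamma^*$. In (5), write $\lambda_b=|K_b|p$ with $p$ primitive. Then $\iota_p\Lambda=\ker\iota_p=\bigwedge L_b$.
\end{proof}

\subsection{Global computations}
Fix $y\in B^0$. By Lemma \ref{lemm:generate}, the space $B^1$ is simply connected. So every $z\in H_2(B^1;\Z)$ is represented by a map $f\co S^2=D_+\cup D_-\to B^1$ with $f(D_+)=\{y\}$. The restriction $f^*A\to f^*A|_{D_-}$ has kernel $C_0(\R^2)\otimes A_y$. By Bott periodicity, the boundary map is a homomorphism
\[
\partial\co K_*(f^*A|_{D_-})\to K_*(A_y)=\Lambda .
\]
Let $\res\co K_*(f^*A|_{D_-})\to\Lambda$ be the restriction to a point of $\partial D_-$.

\begin{lemm}\label{lemm:sphere}
After tensoring with $\Q$, the map $\res$ is surjective, and $\partial=\pm\iota_{e(z)}\circ\res$ on each of $K_0$ and $K_1$.
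\end{lemm}
\begin{proof}
Let $E=f^*X/S$, and let $E_-$ be its part over $D_-$. As $S$ acts with finite stabilizers, the equivariant Chern character is a natural map $K_S^*(f^*X)\to H^*(E;\Q)$, and similarly over $D_-$. It commutes with restrictions and boundary maps. It is rationally surjective, since its composite with the pull-back from $K^*(E)$ is the ordinary Chern character. Over $y$ it is our identification with $\Lambda$. So it suffices to prove the corresponding statement for the rational \v Cech cohomology of the pair $(E,E_-)$.

Let $T_0\subset T$ be a finite subgroup containing $T_b$ for all $b\in B^1$. Then $E/T_0$ is a principal $T/T_0$-bundle over $S^2$ with rational Chern number $e(z)$. The quotient by $T_0$ induces isomorphisms in rational cohomology, because $T_0$ lies in a connected group. For a principal torus bundle over $S^2$, restriction from the part over $D_-$ to a fibre is an isomorphism. The boundary map is the Wang homomorphism, which is, up to sign, the derivation of $\Lambda_\Q$ sending $\chi\in\Gamma^*$ to $\chi(e(z))$.
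\end{proof}

Thus the subgroups $\iota_v\Lambda\subset\Lambda_\Q$ are visible in $K$-theory for $v=\lambda_b$ and for $v=e(z)$.

\subsection{Determinants}
We now show that these subgroups and $\tau$ determine the vectors $q(v)$ up to signs. The first lemma is a variant of a known fact on matrices with equal principal minors; compare \cite{ES}.

\begin{lemm}\label{lemm:minors}
Let $(w_a)$ and $(w'_a)$ be families spanning real vector spaces $V$ and $V'$ of dimension $n$. Suppose that, for some choice of volume forms,
\[
|\det(w_{a_1},\dots,w_{a_n})|=|\det(w'_{a_1},\dots,w'_{a_n})|
\]
for all $a_1,\dots,a_n$. Then there is an isomorphism $g\co V\to V'$ with $gw_a=\pm w_a'$ for all $a$.
\end{lemm}
\begin{proof}
Choose a basis from the first family. The corresponding vectors of the second family form a basis too. Write the remaining vectors in these bases, as the columns of matrices $C$ and $C'$. Corresponding minors of $C$ and $C'$ have the same absolute value. In particular, $C'_{ia}=\epsilon_{ia}C_{ia}$ for signs $\epsilon_{ia}$ defined on the edges of the bipartite graph of nonzero entries.

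Suppose that the product of the signs along some cycle is $-1$. A shortest such cycle has no chord. The determinant of the corresponding submatrix of $C$ has exactly two nonzero terms $s$ and $t$. The same minor of $C'$ is $\pm(s-t)$, and $|s+t|\ne|s-t|$. This is a contradiction. So $\epsilon_{ia}=\epsilon_i\epsilon_a$ for suitable signs of the rows and columns. The diagonal matrix $(\epsilon_i)$ is the required $g$.
\end{proof}

\begin{prop}\label{prop:det}
Let two Killing triples be given, and let $(v_a)$ and $(v_a')$ be families spanning $\Gamma_\Q$ and $\Gamma'_\Q$. Let $\Phi\co\Lambda\to\Lambda'$ be an isomorphism of abelian groups such that $\tau'\Phi$ is a nonzero multiple of $\tau$ and
\[
\Phi(\iota_{v_a}\Lambda)=\iota_{v_a'}\Lambda'\qquad\text{for all }a .
\]
Then there is an isomorphism $g\co V\to V'$ with $gq(v_a)=\pm q'(v'_a)$ for all $a$.
\end{prop}
\begin{proof}
Comparing ranks gives $N=N'$. Clearly $v_a=0$ if and only if $v_a'=0$, and we discard these indices. Write $v_a=d_ap_a$ with $d_a>0$ and $p_a\in\Gamma$ primitive. Then $\iota_{v_a}\Lambda=d_a\Lambda_a$, where $\Lambda_a=\ker(\iota_{p_a}\co\Lambda\to\Lambda)$ is a nonzero direct summand. Hence $d_a=d'_a$ and $\Phi(\Lambda_a)=\Lambda'_a$.

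Let $I$ be a set of $j$ indices. Let $P_I\subset\Gamma$ be the subgroup generated by the $p_a$, $a\in I$, and $\overline P_I$ its saturation. We have
\[
\Lambda_I:=\bigcap_{a\in I}\Lambda_a=\bigwedge P_I^\perp ,
\]
which has rank $2^{N-\rk P_I}$. Thus $\rk P_I=\rk P_I'$. Assume that this rank is $j$.

We claim that
\begin{equation}\label{eq:index}
[\overline P_I:P_I]=[\overline P{}'_I:P'_I].
\end{equation}
Choose a basis $\gamma_1,\dots,\gamma_N$ of $\Gamma$ such that $m_1\gamma_1,\dots,m_j\gamma_j$ is a basis of $P_I$, with $m_i\geq1$. Fix a prime $\ell$. As each $p_a$ is primitive, the group
\[
Q_k=\bigcap_{a\in I}(\Lambda_a+\ell^k\Lambda)\big/\ell^k\Lambda
\]
is the common kernel on $\Lambda/\ell^k\Lambda$ of the contractions with elements of $P_I$. In the monomial basis $\gamma^*_J$, it consists of the sums $\sum_Jx_J\gamma_J^*$ with $m_ix_J=0$ for all $i\in J$, $i\le j$. Therefore
\[
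|Q_k|/|Q_{k-1}|=\ell^{\,2^{N-j+s_k}},\qquad s_k=\#\{i\le j\mid \ell^k\text{ divides }m_i\}.
\]
The orders $|Q_k|$ are preserved by $\Phi$. So the numbers $s_k$ are preserved, and their sum is the $\ell$-adic valuation of $m_1\cdots m_j$. This proves \eqref{eq:index}.

By \eqref{eq:trace}, we have $\tau(\Lambda_I)\neq0$ if and only if $P_I^\perp$ spans $\h^*$ after restriction. This happens if and only if the $q(p_a)$, $a\in I$, are linearly independent in $V$. The $q(p_a)$ span $V$, so $n$ is the largest $j$ for which this occurs. Hence $n=n'$.

Now let $j=n$. Then $P_I^\perp$ has rank $r$, and $\tau(\Lambda_I)$ is generated by $(\gamma^*_{n+1}\wedge\dots\wedge\gamma^*_N)(\eta_1,\dots,\eta_r)$. Up to sign, this number is the determinant of $(\gamma_1,\dots,\gamma_n,\eta_1,\dots,\eta_r)$ with respect to the lattice $\Gamma$. In other words, for a volume form on $V$ independent of $I$,
\[
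\tau(\Lambda_I)=t_I\Z,\qquad t_I=|\det(q(\gamma_1),\dots,q(\gamma_n))| .
\]
It follows that
\[
\bigl|\det(q(v_a))_{a\in I}\bigr|=t_I\,[\overline P_I:P_I]\prod_{a\in I}d_a .
\]
The right-hand side agrees with that for the second triple up to a factor independent of $I$. If $|I|=n$ and $\rk P_I<n$, both determinants vanish. So Lemma \ref{lemm:minors} applies.
\end{proof}

\section{The fundamental theorems}\label{sec:fund}

\begin{theo}\label{theo:triple}
Two Killing triples are equivalent if and only if their algebras $A$ and $A'$ are Morita equivalent.
\end{theo}

\begin{theo}\label{theo:main}
Let $F$ and $F'$ be Riemannian foliations on compact connected simply connected manifolds $M$ and $M'$. Then $C^*(M,F)$ and $C^*(M',F')$ are Morita equivalent if and only if the holonomy pseudogroups of $F$ and $F'$ are topologically equivalent.
\end{theo}

\begin{proof}[Proof of Theorem \ref{theo:triple}]
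Equivalent triples have topologically equivalent pseudogroups, hence Morita equivalent algebras.

Conversely, suppose that $A$ and $A'$ are Morita equivalent. They are separable, so there is an isomorphism $\Psi$ between their stabilizations \cite{BGR}. By Lemma \ref{lemm:center}, it induces a homeomorphism $\varphi\co B\to B'$, and it is an isomorphism of fields over $\varphi$. It therefore induces an isomorphism of sheaves $\K\cong\varphi^*\K'$, and stable isomorphisms between $f^*A$ and $(\varphi f)^*A'$ compatible with restriction.

By Lemma \ref{lemm:local} (3), we have $\varphi(B^0)=B'^0$. Since $B^0$ is connected, the isomorphism of sheaves is given over $B^0$ by a single isomorphism of groups
\[
\Phi\co\Lambda\to\Lambda' .
\]
It preserves the trace up to a factor, and $\Phi(\Lambda_b)=\Lambda'_{\varphi(b)}$ for all $b\in B$. In particular $N=N'$.

By Lemma \ref{lemm:local} (1), the map $\varphi$ preserves $\dim G_b$. By Lemma \ref{lemm:recognize}, it maps $B^1$ onto $B'^1$ and $B^\partial$ onto $B'^\partial$. On these sets $G_b$ is abelian, so $\varphi$ preserves $|K_b|$ by Lemma \ref{lemm:local} (2). On $B^1$ it also preserves $|T_b|$, by Lemma \ref{lemm:local} (4) if $N\ge1$ and trivially if $N=0$. Hence it preserves $|G_b|=|K_b||T_b|$ there. This is condition (1) of Proposition \ref{prop:reconstruct}.

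Lemmas \ref{lemm:local} (5) and \ref{lemm:sphere} give
\[
\Phi(\iota_{\lambda_b}\Lambda)=\iota_{\lambda'_{\varphi(b)}}\Lambda',\qquad
\Phi(\iota_{e(z)}\Lambda)=\iota_{e'(\varphi_*z)}\Lambda'
\]
for all $b\in B^\partial$ and $z\in H_2(B^1;\Z)$. By Lemma \ref{lemm:generate}, the vectors on the two sides span $\Gamma_\Q$ and $\Gamma'_\Q$. So Proposition \ref{prop:det} yields an isomorphism $g\co V\to V'$ with
\[
gq(\lambda_b)=\pm q'(\lambda'_{\varphi(b)}),\qquad gq(e(z))=\pm q'(e'(\varphi_*z)).
\]
The classes $z$ for which the second equation holds with a given sign form a subgroup. A group is not the union of two proper subgroups, so one sign works for all $z$. Replacing $g$ by $-g$ if necessary, we obtain conditions (2) and (3) of Proposition \ref{prop:reconstruct}. Hence the triples are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The ``if'' part was recalled in Section \ref{sec:pre2}. For the converse, choose Killing triples for $F$ and $F'$ by Theorem \ref{theo:HS}. Their algebras are Morita equivalent to $C^*(M,F)$ and $C^*(M',F')$. By Theorem \ref{theo:triple} the triples are equivalent, so their pseudogroups are topologically equivalent.
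\end{proof}

\begin{coro}\label{coro:actions}
Let $\R^r$ and $\R^{r'}$ act faithfully, locally freely and isometrically on compact connected simply connected Riemannian manifolds $M$ and $M'$. Then $C(M)\rtimes\R^r$ and $C(M')\rtimes\R^{r'}$ are Morita equivalent if and only if there is a homeomorphism $M\to M'$ that is equivariant with respect to a linear isomorphism $\R^r\to\R^{r'}$.
\end{coro}
\begin{proof}
Let $T$ be the closure of $\R^r$ in the isometry group. Then $(M,T,\R^r)$ is a Killing triple, and its algebra is Morita equivalent to $C(M)\rtimes\R^r$. Apply Theorem \ref{theo:triple}.
\end{proof}

This applies, for example, to the Reeb flows of compact simply connected irregular Sasakian manifolds.

\begin{rema}
By Example \ref{exam:tori}, simple connectivity cannot be omitted from Theorem \ref{theo:main}. By Example \ref{exam:points}, applied to an exotic sphere, topological equivalence cannot be replaced by smooth equivalence.
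\end{rema}

\section{Marked fans}\label{sec:fan}
We recall the setting of \cite{Ishida-maximal, Ishida-transverse}. Let $M$ be a compact connected complex manifold with an effective holomorphic action of a compact torus $\widehat T$. The action is \emph{maximal} if $\dim\widehat T+\dim\widehat T_x=\dim M$ for some $x\in M$. The subalgebra $\widehat\h=\widehat\tt\cap J\widehat\tt$ acts locally freely, and its orbits are the leaves of the \emph{canonical foliation} $F$. The \emph{marked fan} of $M$ consists of the following data.
\begin{enumerate}
\item The vector space $\widetilde V=\widehat\tt/\widehat\h$, whose dimension is the complex codimension of $F$.
\item The image $\widetilde\Gamma\subset\widetilde V$ of the lattice of $\widehat T$.
\item A complete simplicial fan in $\widetilde V$, with a marked generator $\widetilde\lambda_i\in\widetilde\Gamma$ on each ray.
\end{enumerate}
The $\widetilde\lambda_i$ are the images of the circles that fix complex hypersurfaces of $M$. By \cite[Theorem 4.3]{Ishida-transverse}, two such manifolds have isomorphic marked fans if and only if a third one is an equivariant holomorphic principal torus bundle over both.

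We call $F$ \emph{totally irrational} if $\widetilde\Gamma$ is dense in $\widetilde V$, that is, if $\exp\widehat\h$ is dense in $\widehat T$. This holds whenever $M$ has algebraic dimension zero. Indeed, $M$ is the quotient of a toric variety by a subgroup of $\widehat T^\C$ whose Lie algebra lies in $\widehat\h\otimes\C$. So a nontrivial character vanishing on $\widehat\h$ descends to a nonconstant meromorphic function on $M$.

\begin{defn}
Two marked fans are \emph{isomorphic up to signs} if there are an isomorphism $i\mapsto i'$ of their underlying simplicial complexes and a linear isomorphism $g\co\widetilde V\to\widetilde V'$ such that $g(\widetilde\Gamma)=\widetilde\Gamma'$ and $g(\widetilde\lambda_i)=\pm\widetilde\lambda'_{i'}$ for all $i$.
\end{defn}

\begin{theo}\label{theo:fan}
Let $M$ and $M'$ be compact connected simply connected complex manifolds with maximal torus actions, and let $F,F'$ be their canonical foliations. Suppose that $F$ is totally irrational. Then the following are equivalent.
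\begin{enumerate}
\item $C^*(M,F)$ and $C^*(M',F')$ are Morita equivalent.
\item The holonomy pseudogroups of $F$ and $F'$ are topologically equivalent.
\item The marked fans of $M$ and $M'$ are isomorphic up to signs.
\end{enumerate}
\end{theo}
\begin{proof}
Let $T_0$ be the maximal compact subgroup of the Lie group $\exp\widehat\h$. It is a torus acting locally freely. Put
\[
Y=M/T_0,\qquad T=\overline{\exp\widehat\h}/T_0,\qquad H=\exp\widehat\h/T_0 .
\]
This is a Killing triple with the same pseudogroup as $F$, and we form the one of $F'$ in the same way. By Theorems \ref{theo:triple} and \ref{theo:main}, each of (1) and (2) says that these triples are equivalent.

As $F$ is totally irrational, we have $V=\widetilde V$, $q(\Gamma)=\widetilde\Gamma$ and $B=M/\widehat T$, and the groups $G_b$ are the stabilizers of $\widehat T$ on $M$. A torus bundle over $M$ is a complex moment-angle manifold with the same simplicial complex \cite[Lemma 7.1]{Ishida-transverse}, \cite{PU}. So $B$ is the cone over the barycentric subdivision of this complex, with its standard faces. The open faces of codimension $j$ correspond to the $j$-dimensional cones, and they are the connected components of $\{b\mid\dim T_b=j\}$. The set $B^1=B^0$ is the interior of $B$, which is contractible. The set $B^\partial$ is the union of the open facets, and $q(\lambda_b)=\pm\widetilde\lambda_i$ on the $i$-th of them.

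Suppose that (3) holds. Then $F'$ is totally irrational too, and the isomorphism of complexes gives a face-preserving homeomorphism $B\to B'$. Together with $g$, it satisfies the hypotheses of Proposition \ref{prop:reconstruct}. So the triples are equivalent.

Conversely, suppose that the triples are equivalent. The equivalence induces a homeomorphism $\varphi\co B\to B'$ that preserves $\dim T_b$, and an isomorphism $g\co V\to V'$ with $gq(\Gamma)=q'(\Gamma')$. At a vertex $b$ of $B$ we have $\dim T_b=\dim B$. Since $H'$ acts locally freely,
\[
2\dim\widetilde V'-\dim V'=\dim B'=\dim T'_{\varphi(b)}\le\dim V' .
\]
As $V'\subset\widetilde V'$, we get $V'=\widetilde V'$. So $F'$ is totally irrational, and the description above applies to $B'$. Hence $\varphi$ maps faces to faces and induces an isomorphism of the simplicial complexes. The equivalence also preserves the circles $T_b$ and the orders $|K_b|$ on the open facets, so it preserves the vectors $\lambda_b$ up to sign. This proves (3).
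\end{proof}

Call two rays of a complete simplicial fan \emph{opposite} if they complete the same cone of codimension $1$ to its two adjacent maximal cones.

\begin{coro}\label{coro:signs}
In Theorem \ref{theo:fan}, suppose in addition that any two rays of the fan of $M$ are joined by a chain of opposite rays. Then $C^*(M,F)$ and $C^*(M',F')$ are Morita equivalent if and only if the marked fans are isomorphic. In this case $F$ and $F'$ have the same transverse complex structure.
\end{coro}
\begin{proof}
Suppose that $g(\widetilde\lambda_i)=\epsilon_i\widetilde\lambda'_{i'}$ as in Theorem \ref{theo:fan} (3). Opposite rays lie on different sides of the hyperplane spanned by their common wall, in both fans. So $\epsilon_i=\epsilon_j$ whenever $i$ and $j$ are opposite. Hence all signs agree, and $g$ or $-g$ is an isomorphism of marked fans. The last assertion follows from \cite[Theorems 3.4 and 4.3]{Ishida-transverse}, since the bundle projections there are holomorphic.
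\end{proof}

The hypothesis holds, for example, for the fan over the boundary of a simplex and for a two-dimensional fan with an odd number of rays.

\end{document}
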